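\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,latexsym}
\begin{document}
\renewcommand{\emptyset}{\varnothing}
\newcommand{\mvd}{\twoheadrightarrow}
\newcommand{\jd}[1]{\mathord{\Join}[#1]}
\newcommand{\cl}{\mathop{\rm cl}\nolimits}
\newcommand{\row}[2]{\langle #1,#2\rangle}
\newcommand{\sd}{\mathbin{\triangle}}
\newcommand{\inst}{{\cal I}}
\newcommand{\qed}{\hspace*{1em}\hfill\rule{1.2ex}{1.2ex}}

\newtheorem{theor}{Theorem}
\newtheorem{propo}{Proposition}
\newtheorem{defin}{Definition}
\newtheorem{corol}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{fact}{Fact}

\title{The complexity of implication \\ for join dependencies}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}

We determine the complexity of deciding whether a set of join dependencies
implies another join dependency. This problem has been known since the early
1980s to be NP-hard and solvable in exponential time. We show that it is
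EXPTIME-complete, even if all premises are multivalued dependencies and the
conclusion has only three components. More generally, for every fixed Venn
diagram of the components of the conclusion, the problem is in P if the
diagram is acyclic and EXPTIME-complete otherwise. The proof adapts a method
for solving set equations that was developed for type inference in the
relational algebra.

\end{abstract}

\section{Introduction}

A relation can often be stored as several of its projections and recovered
from them by a natural join. Whether this is safe depends on the constraints
that the relation is known to satisfy. For example, let $r$ be a relation over
the attributes $A$, $B$, $C$ and $D$ that satisfies the multivalued
dependencies $D \mvd B$ and $AB \mvd C$. Then
$$ r = \pi_{BCD}(r) \Join \pi_{AD}(r) \Join \pi_{ABC}(r). $$
The first dependency lets us combine tuples from the first two projections,
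and the second lets us combine the outcome with a tuple from the third.
Neither dependency is enough alone, and no two of the projections are enough
either. One says that the decomposition is {\em lossless}, or that the two
premises {\em imply\/} the join dependency $\jd{BCD,AD,ABC}$.

How hard is it to decide such implications? The question is one of the oldest
in database theory. Aho, Beeri and Ullman \cite{abu} tested losslessness in
polynomial time under functional dependencies, but their test for multivalued
dependencies may take exponential time. The chase of Maier, Mendelzon and
Sagiv \cite{mms} handles arbitrary join dependencies as premises, again in
exponential time. Maier, Sagiv and Yannakakis \cite{msy} proved the problem
NP-hard, using a result of Beeri and Vardi, and Fischer and Tsou \cite{ft}
proved NP-hardness for premises that are all multivalued. To our knowledge,
the gap between NP-hardness and exponential time has stood ever since, both
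for the general problem and for multivalued premises. Background can be found
in \cite{ahv,kanellakis}.

In this paper we close the gap: both problems are EXPTIME-complete. In
particular, without any complexity assumption, neither has a polynomial-time
algorithm. Hardness already holds for a decomposition into three projections,
as in the example. This is optimal, since the case of two projections is in
P\@.

Our method comes from the work of Van den Bussche and Waller \cite{vdbw} on
polymorphic type inference for the relational algebra, which does not deal
with dependencies. They describe a family of attribute sets by the regions of
its Venn diagram, so that an attribute is characterized by the sets that
contain it. To solve a system of set equations, they list the possible regions
and strike out those that violate an equation. What remains is the most
general solution. We observe that a chase step with a multivalued dependency
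is a set equation of this kind, and that the regions of its solution spell out
the dependency. We can therefore write down a derivation first and solve for
the attributes and the dependencies afterwards. Because the solution is
general enough, each dependency performs the step it was made for and no
other. This is how we grow an arbitrary initial relation out of just three
tuples.

The closest earlier lower bound is that of Chandra, Lewis and Makowsky
\cite{clm}, who proved implication EXPTIME-complete for full implicational
dependencies. Like them, we simulate a machine by the chase. Their
dependencies, however, may contain arbitrary patterns of equal values, in the
premises as well as in the conclusion. A multivalued dependency can only swap
parts of two tuples, and it does so for {\em every\/} two tuples that agree on
its left-hand side. Moreover, the chase for a join dependency starts from a
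very special tableau. Overcoming these two restrictions is the main work.

Venn diagrams also give us a way to say exactly which conclusions are hard. We
call the diagram of the components of a join dependency its {\em shape}. For
acyclic shapes, implication is in P by classical results \cite{bfmy,msy}. We
show that every other shape gives an EXPTIME-complete problem.

\section{Preliminaries}

\subsection{Relations and dependencies}
Let $U$ be a finite set of {\em attributes}. A {\em tuple\/} over $U$ maps $U$
to an infinite universe of values, which includes $0$ and $1$. A {\em
relation\/} is a finite set of tuples.

A {\em join dependency\/} (JD) over $U$ has the form $\jd{R_1,\ldots,R_p}$,
where the {\em components\/} $R_i$ are sets with union $U$. A relation $r$
satisfies it if $r$ contains every tuple $t$ such that, for each $i$, some
tuple of $r$ agrees with $t$ on $R_i$. Dropping a component that is contained
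in another one does not change the meaning.

Let $U$ be the disjoint union of $X$, $Y$ and $Z$. The {\em multivalued
dependency\/} (MVD) $X \mvd Y \mid Z$ is the JD $\jd{X \cup Y, X \cup Z}$. It
says that if two tuples of the relation agree on $X$, then swapping their
$Z$-parts again gives tuples of the relation. We call $X$ the {\em left-hand
side}. Any two of the three sets determine the third, and we also write
$X \mvd Y$.

For a set $\Sigma$ of JDs and a JD $\sigma$, all over $U$, we write $\Sigma
\models \sigma$ if every relation that satisfies $\Sigma$ satisfies $\sigma$.
Hardness always refers to polynomial-time many-one reductions.

\subsection{Known results}
A {\em join tree\/} for a list of finite sets $e_1,\ldots,e_p$ is a tree on
$\{1,\ldots,p\}$ in which, for each element $a$, the nodes $i$ with $a \in
e_i$ form a connected subtree. The list is {\em acyclic\/} if it has a join
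tree, and {\em cyclic\/} otherwise. Its {\em graph\/} has the elements of the
$e_i$ as vertices, two being adjacent if they occur together in some $e_i$.

We use the following results.

\begin{fact}[\cite{mms}] \label{factchase}
Whether a set of JDs implies a JD is decidable in exponential time.
\end{fact}

\begin{fact}[\cite{msy}] \label{factmvd}
Whether a set of JDs implies an MVD is decidable in polynomial time.
\end{fact}

\begin{fact}[\cite{bfmy}] \label{factacyclic}
A list of sets is acyclic if and only if its graph has no chordless cycle of
length at least four and every clique of its graph is contained in one of the
sets. A JD whose components have a join tree is equivalent to the set of MVDs
$\jd{V,V'}$, one for each edge of the tree, where $V$ and $V'$ are the unions
of the components on the two sides of the edge.
\end{fact}

\begin{fact}[\cite{cks}] \label{factalt}
Every language in EXPTIME is accepted by an alternating Turing machine in
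polynomial space.
\end{fact}

\section{Generated rows}

Our constructions only need the values $0$ and $1$. A {\em row\/} over $U$ is
a subset of $U$, which we identify with its characteristic tuple. So two rows
agree on $X$ if they have the same intersection with $X$.

\begin{defin} \rm
Let the rows $u$ and $v$ agree on $X$. Their {\em exchange\/} by the MVD $X
\mvd Y \mid Z$ produces the two rows
$$ (u - Z) \cup (v \cap Z) \qquad {\rm and} \qquad (v - Z) \cup (u \cap Z). $$
For a set $\Sigma$ of MVDs and a set $s$ of rows, $\cl_\Sigma(s)$ is the
smallest set of rows that contains $s$ and is closed under exchanges by
members of $\Sigma$. Its elements are said to be {\em generated\/} from $s$.
\end{defin}
A set of rows is closed under exchanges precisely if it satisfies $\Sigma$ as
a relation. If $u$ and $v$ differ only inside $Y$, or only inside $Z$, their
exchange returns $u$ and $v$. We then call the exchange {\em idle}.

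The following lemma is a special case of the correctness of the chase
\cite{abu,mms}.

\begin{lemma} \label{lemmachase}
Let $P_1,\ldots,P_p$ be a partition of $U$ with $p \geq 2$, and let $\Sigma$
be a set of MVDs. Then $\Sigma \models \jd{U-P_1,\ldots,U-P_p}$ if and only if
$\emptyset \in \cl_\Sigma(\{P_1,\ldots,P_p\})$.
\end{lemma}
{\bf Proof.} The closure satisfies $\Sigma$, and the row $\emptyset$ agrees
with the row $P_i$ on $U - P_i$. So if the implication holds, the closure
contains $\emptyset$.

Conversely, let $r$ satisfy $\Sigma$, and let $t$ be a tuple that agrees with
$t_i \in r$ on $U - P_i$, for each $i$. For a row $u$, let $h(u)$ be the tuple
whose value at $A \in P_i$ is $t_i(A)$ if $A \in u$, and $t(A)$ otherwise. This
value depends only on whether $A \in u$. Hence the rows $u$ with $h(u) \in r$
are closed under exchanges. They include each $P_i$, as $h(P_i) = t_i$. If
$\emptyset$ is generated, it follows that $t = h(\emptyset) \in r$. \qed

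\bigskip
As an intermediate problem we use the {\em generation problem\/}: given a set
$\Sigma$ of MVDs, arbitrary {\em initial rows\/} $t_0,\ldots,t_m$, and a {\em
target row\/} $t$, decide whether $t \in \cl_\Sigma(\{t_0,\ldots,t_m\})$.

\section{Examples of exchanges} \label{secexamples}

In the example from the Introduction, the components miss the sets $\{A\}$,
$\{B,C\}$ and $\{D\}$. The MVD $D \mvd B \mid AC$ exchanges the first two of
these rows into $\{C\}$ and $\{A,B\}$. Then $AB \mvd C \mid D$ exchanges
$\{C\}$ and $\{D\}$ into $\{C,D\}$ and $\emptyset$. By
Lemma~\ref{lemmachase}, this proves the implication.

Next suppose that we want to turn two disjoint rows $a_1$ and $a_2$ into two
disjoint rows $b_1$ and $b_2$. Writing union as concatenation, as in
\cite{vdbw}, we need the set equation $a_1a_2 = b_1b_2$. Its most general
solution has four pairwise disjoint regions:
$$ \begin{array}{ll}
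a_1 = c_1c_2 \qquad & b_1 = c_1c_3 \\
a_2 = c_3c_4 & b_2 = c_2c_4.
\end{array} $$
The regions tell us which dependency to use. If $X$ is the set of all
remaining attributes, then
$$ X \mvd c_1c_4 \mid c_2c_3 $$
exchanges $a_1$ and $a_2$ into $b_1$ and $b_2$. The danger is that this
dependency also acts on all other pairs of rows that agree on $X$.

Our last example shows one way to make such side effects harmless. Store a bit
in two attributes $A^0$ and $A^1$, as in dual-rail logic, and consider $A^0
\mvd A^1 \mid Z$. Among rows that contain exactly one of $A^0$ and $A^1$,
every exchange is idle, because rows that agree on $A^0$ also agree on $A^1$.
Yet for $z,z' \subseteq Z$ the same dependency exchanges $\{A^1\} \cup z$ and
$z'$ into $\{A^1\} \cup z'$ and $z$. So it can erase or write the bit, but
only with the help of a row in which the bit is absent.

\section{Shapes and implication --- Formal definitions}

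\subsection{Shapes}
A {\em shape\/} $\Gamma$ is a list $e_1,\ldots,e_p$ of finite sets of {\em
type variables}. In the terminology of \cite{vdbw}, it is a type context
without special attributes. An {\em instantiation\/} $\inst$ assigns pairwise
disjoint finite sets of attributes to the type variables. It is {\em full\/}
if none of these sets is empty. We put
$$ \inst(e_i) := \bigcup_{a \in e_i} \inst(a) \qquad {\rm and} \qquad
\inst(\Gamma) := \jd{\inst(e_1),\ldots,\inst(e_p)}. $$
Every JD arises in this way, with one type variable for each nonempty region
of the Venn diagram of its components. The smallest cyclic shape is the {\em
triangle\/} $a_2a_3,\ a_1a_3,\ a_1a_2$. Its instantiations give the JDs of
Lemma~\ref{lemmachase} with $p=3$.

\subsection{The implication problem for a shape}
\begin{defin} \rm
The {\em implication problem for $\Gamma$\/} is the following: given an
instantiation $\inst$ of $\Gamma$ and a set $\Sigma$ of JDs over the
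attributes of $\inst(\Gamma)$, decide whether $\Sigma \models \inst(\Gamma)$.
\end{defin}

Our main result classifies these problems.

\begin{theor}[Dichotomy] \label{theormain}
If\/ $\Gamma$ is acyclic, the implication problem for $\Gamma$ is in P\@. If\/
$\Gamma$ is cyclic, the problem is EXPTIME-complete, even when the
instantiation is full and all premises are MVDs.
\end{theor}

The upper bounds are known. Membership in EXPTIME is Fact~\ref{factchase}. A
join tree for $\Gamma$ is also one for $\inst(\Gamma)$, so the acyclic case
follows from Facts \ref{factmvd} and~\ref{factacyclic}. The lower bound
occupies the rest of the paper. After some preparation in
Section~\ref{secchains}, we show that the generation problem is hard
(Section~\ref{secmachine}), reduce it to the triangle
(Section~\ref{secthree}), and reduce the triangle to every cyclic shape
(Section~\ref{seccyclic}).

\section{Solving chains of set equations} \label{secchains}

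A {\em chain\/} of length $T$ over $U$ is a sequence of rows $L_0,\ldots,L_T$
in which consecutive rows are disjoint. For $0 \leq k < T$ we put
$$ M_k := U - (L_k \cup L_{k+1}). $$
For $0<j<T$, the set $U - L_j$ is then partitioned in two ways, which gives
the equation
$$ L_{j-1} \, M_{j-1} = L_{j+1} \, M_j. $$
Let $\delta_j$ be the MVD $X \mvd Y \mid Z$ with $X = L_j$ and $Z = L_{j-1}
\sd L_{j+1}$, where $\sd$ is symmetric difference.

\begin{lemma} \label{lemmasquare}
The MVD $\delta_j$ exchanges $L_{j-1}$ and $M_{j-1}$ into $L_{j+1}$ and $M_j$.
These four rows are disjoint from $L_j$, and they form a set closed under
$\delta_j$.
\end{lemma}
{\bf Proof.} As in Section~\ref{secexamples}, $U - L_j$ splits into the
regions
$$ \begin{array}{ll}
c_1 = L_{j-1} \cap L_{j+1} \qquad & c_2 = L_{j-1} \cap M_j \\
c_3 = M_{j-1} \cap L_{j+1} & c_4 = M_{j-1} \cap M_j,
\end{array} $$
and $\delta_j$ is $L_j \mvd c_1c_4 \mid c_2c_3$. The four rows are $c_1c_2$,
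$c_4c_3$, $c_1c_3$ and $c_4c_2$, in this order. They are all the combinations
of a $Y$-part $c_1$ or $c_4$ with a $Z$-part $c_2$ or $c_3$. \qed

\bigskip
Thus $\delta_1,\ldots,\delta_{T-1}$ generate all the $L_k$ and $M_k$ from the
three rows $L_0$, $L_1$ and $M_0$, which partition $U$. To keep them from
generating anything else, we want a chain that is as general as possible.

Following \cite{vdbw}, describe an attribute by the set $S$ of indices $k$
such that it lies in $L_k$. The only sets that must be struck out are those
with two consecutive elements. This leaves exponentially many regions, but the
small ones will do. Let $K$ consist of one attribute $[S]$ for each $S
\subseteq \{0,\ldots,T\}$ that has at most two elements and no two consecutive
ones. We write $[\,]$, $[k]$ and $[j,k]$ for these attributes. Put
$$ \begin{array}{ll}
\lambda_k := \{[S] \in K \mid k \in S\} & (0 \leq k \leq T), \\[1ex]
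\mu_k := \{[S] \in K \mid k \notin S \mbox{ and } k+1 \notin S\} \quad &
(0 \leq k < T).
\end{array} $$
Then $\lambda_0,\ldots,\lambda_T$ is a chain over $K$, and $\mu_k = K -
(\lambda_k \cup \lambda_{k+1})$. The attributes $[\,]$ and $[k]$ show that all
these sets are nonempty and pairwise different. Finally, let $K_0$ be the set
of those $[S] \in K$ for which $S$ contains no multiple of $4$.

\begin{theor}[Separation] \label{theorsep}
Let $\nu$ and $\nu'$ be two different sets among the $\lambda_k$ and $\mu_k$.
\begin{enumerate}
\item
If they agree on $\lambda_j$, where $1 \leq j \leq T$, then both are among
$\lambda_{j-1}$, $\mu_{j-1}$, $\lambda_{j+1}$ and $\mu_j$. (For $j=T$ the last
two do not exist.)
\item
If they agree on $K_0$, then both have the form $\lambda_{4i}$.
\end{enumerate}
\end{theor}
{\bf Proof.} For the first part, let $J := \{k \mid 0 \leq k \leq T,\ |k-j|
\geq 2\}$. The elements of $\lambda_j$ are $[j]$ and the $[j,k]$ with $k \in
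J$. For each $\nu$ we record whether $[j] \in \nu$, and the set of $l \in J$
such that exactly one of $[j]$ and $[j,l]$ is in $\nu$:
$$ \begin{array}{l|c|l}
\nu & [j] \in \nu & \mbox{set} \\ \hline
\lambda_{j-1},\ \mu_{j-1},\ \lambda_{j+1},\ \mu_j & \mbox{no} & \emptyset \\
\lambda_k \mbox{ with } k \in J & \mbox{no} & \{k\} \\
\lambda_j & \mbox{yes} & \emptyset \\
\mu_k \mbox{ with } k \neq j-1,\,j & \mbox{yes} & \{k,k+1\} \cap J
\end{array} $$
The set in the last line is $\{j-2\}$ for $k=j-2$, is $\{j+2\}$ for $k=j+1$,
and is $\{k,k+1\}$ otherwise. So only the sets in the first line share their
record with another set. Sets that agree on $\lambda_j$ have the same record,
which proves the claim.

For the second part, $K_0$ contains $[\,]$ and every $[l]$ with $l$ not a
multiple of $4$. The attribute $[\,]$ is in every $\mu_k$ and in no
$\lambda_k$. The set $\lambda_k$ contains $[l]$ only for $l=k$, so two
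different $\lambda$'s can agree on $K_0$ only if both indices are multiples of
$4$. The set $\mu_k$ misses $[l]$ exactly for $l \in \{k,k+1\}$. After removing
multiples of $4$, these index sets are $\{4i+1\}$, $\{4i+1,4i+2\}$,
$\{4i+2,4i+3\}$ and $\{4i+3\}$ for $k = 4i,\ldots,4i+3$. They are pairwise
different. \qed

\bigskip
For instance, with $T=3$ there are eight attributes, and
$$ \begin{array}{ll}
\lambda_0 = \{[0],[0,2],[0,3]\} \qquad & \mu_0 = \{[\,],[2],[3]\} \\
\lambda_1 = \{[1],[1,3]\} & \mu_1 = \{[\,],[0],[3],[0,3]\} \\
\lambda_2 = \{[2],[0,2]\} & \mu_2 = \{[\,],[0],[1]\} \\
\lambda_3 = \{[3],[0,3],[1,3]\}.
\end{array} $$
The MVD $\delta_1$ has left-hand side $\lambda_1$ and swaps the attributes
$[0]$, $[0,3]$ and $[2]$. It turns $\lambda_0$ and $\mu_0$ into $\lambda_2$
and $\mu_1$. The other three rows meet $\lambda_1$ in three different nonempty
sets, so $\delta_1$ finds no partner for them.

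\section{Simulating an alternating machine} \label{secmachine}

\begin{theor} \label{theorgen}
The generation problem is EXPTIME-hard.
\end{theor}

\subsection{Two conventions}

In this section and the next, the attributes are divided into {\em control
attributes\/} and {\em data attributes}. The control attributes in a row form
its {\em layer}, and the data attributes its {\em content}. We write
$\row{\ell}{d}$ for the row with layer $\ell$ and content $d$.

For a set $V$ and a mapping $w : V \to \{0,1\}$, the {\em code\/} of $w$ is
$$ \widehat w := \{(A,w(A)) \mid A \in V\} \subseteq V \times \{0,1\}. $$
We call $(A,0)$ and $(A,1)$ the {\em twins\/} of $A$. A code contains exactly
one twin of each $A$.

\subsection{Programs}

A {\em program\/} has a finite set of states, including $q_{\rm in}$ and
$q_{\rm acc}$, a set of cells $\{1,\ldots,n\}$, and a finite set of {\em
rules}. A rule has the form
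$$ c: \quad (q,b) \leftarrow (q',b'),\ (q'',b''), $$
where $c$ is a cell, $q,q',q''$ are states, and $b,b',b''$ are bits. A {\em
configuration\/} is a pair $(q,w)$ with $w \in \{0,1\}^n$. We write ${\bf 0}$
and ${\bf 1}$ for the constant words, and $w[c:=b]$ for $w$ with cell $c$ set
to $b$. The {\em accepting\/} configurations form the smallest set that
contains $(q_{\rm acc},{\bf 0})$ and, for each rule as above and each $w$,
contains $(q,w[c:=b])$ whenever it contains both $(q',w[c:=b'])$ and
$(q'',w[c:=b''])$.

It is EXPTIME-hard to decide whether $(q_{\rm in},{\bf 0})$ is accepting.
Indeed, take a machine as in Fact~\ref{factalt}. We may assume that it has one
tape, over $\{0,1\}$, that every universal configuration has exactly two
successors, and that it clears its tape and returns its head before accepting.
For a given input, add states that first write this input on an all-zero tape,
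and make the head position part of the state. The two moves from a universal
state and a scanned bit then form one rule. Every other move forms a rule
whose two premises are equal.

\subsection{The construction}

Fix a program. The set $D$ of data attributes consists of the twins of the
cells and one extra attribute $F$. The control attributes are the states and,
for each rule $\rho$, four attributes $G_\rho^0$, $G_\rho^1$, $H_\rho^0$ and
$H_\rho^1$. We use the layers $\{q\}$, written simply as $q$, and
$$ \rho^{ij} := \{G_\rho^i,H_\rho^j\} \qquad (i,j \in \{0,1\}). $$
For a rule $\rho$ as above, we call $\rho^{11}$, $\rho^{01}$ and $\rho^{10}$
its {\em ports}, and say that they are {\em linked\/} to $(q,b)$, $(q',b')$
and $(q'',b'')$, respectively.

For each rule $\rho$, with cell $c$, the set $\Sigma$ contains the following
MVDs $X \mvd Y \mid Z$. In each case $X$ is the complement of $Y \cup Z$.
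\begin{enumerate}
\item
For each port $\pi$ of $\rho$, linked to $(p,a)$ say, the {\em link\/} with
$$ Y = \{p\} \cup \pi \cup \{(c,a)\} \qquad {\rm and} \qquad
Z = D - \{(c,0),(c,1)\}. $$
The only data attribute in its left-hand side is $(c,1-a)$.
\item
The {\em gate\/} with $Y = \{G_\rho^0,G_\rho^1\}$ and $Z =
\{H_\rho^0,H_\rho^1\}$.
\end{enumerate}
The initial rows are $\row{q_{\rm acc}}{\widehat{\bf 0}}$ and the following
{\em spare rows}, which are marked by $F$:
\begin{itemize}
\item
for each state $q$, the rows $\row{q}{\widehat{\bf 0} \cup \{F\}}$ and
$\row{q}{\widehat{\bf 1} \cup \{F\}}$;
\item
for each port $\pi$ of a rule with cell $c$, the row $\row{\pi}{(\widehat{\bf
0} - \{(c,0)\}) \cup \{F\}}$.
\end{itemize}
The target is $\row{q_{\rm in}}{\widehat{\bf 0}}$. The construction takes
polynomial time.

\subsection{Correctness proof}

We show that $\row{q}{\widehat w}$ is generated if and only if $(q,w)$ is
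accepting. Consider first the link of a port $\pi$ to $(p,a)$, and contents
$d,d' \subseteq D - \{(c,0),(c,1)\}$. The link exchanges
\begin{equation} \label{eqlink}
\row{p}{d \cup \{(c,a)\}},\ \row{\pi}{d'} \qquad \mbox{into} \qquad
\row{p}{d' \cup \{(c,a)\}},\ \row{\pi}{d}.
\end{equation}

\paragraph{From acceptance to generation.}
We use induction on the definition of acceptance. The row for $(q_{\rm
acc},{\bf 0})$ is initial. Let $\rho$ be a rule as above, and suppose that the
rows for $(q',w[c:=b'])$ and $(q'',w[c:=b''])$ have been generated. Let $d$ be
$\widehat w$ with the twin of $c$ removed. By (\ref{eqlink}), exchanges with
the spare rows of the ports give $\row{\rho^{01}}{d}$ and
$\row{\rho^{10}}{d}$. The gate then gives $\row{\rho^{11}}{d}$. One of the two
spare rows of $q$ contains $(c,b)$. Exchanging with it, again by
(\ref{eqlink}), gives $\row{q}{d \cup \{(c,b)\}}$, which is the row for
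$(q,w[c:=b])$.

\paragraph{From generation to acceptance.}
We define a set $r_\ell$ of contents for each layer $\ell$. For a state $q$,
$$ r_q := \{\widehat w \mid (q,w) \mbox{ is accepting}\} \cup
\{\widehat w \cup \{F\} \mid w \in \{0,1\}^n\}. $$
For a port $\pi$, linked to $(p,a)$, of a rule with cell $c$,
$$ r_\pi := \{d - \{(c,a)\} \mid d \in r_p \mbox{ and } (c,a) \in d\}. $$
Finally, $r_{\rho^{00}} := r_{\rho^{01}} \cap r_{\rho^{10}}$. We have
$r_{\rho^{00}} \subseteq r_{\rho^{11}}$. For contents without $F$ this is the
closure of acceptance under $\rho$, and the contents with $F$ are the same in
all three ports. Hence
\begin{equation} \label{eqgate}
r_{\rho^{01}} \cap r_{\rho^{10}} = r_{\rho^{00}} \cap r_{\rho^{11}}.
\end{equation}
Let $r$ consist of all rows $\row{\ell}{d}$ with $d \in r_\ell$. It contains
the initial rows, so it is enough to show that $r$ is closed under $\Sigma$.

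Take the link of $\pi = \rho^{ij}$ to $(p,a)$, and two rows of $r$ that agree
on its left-hand side. Suppose they have the same layer. Within any one layer,
either all rows contain exactly one twin of $c$, or all rows contain neither.
As the two rows agree on $(c,1-a)$, they also agree on $(c,a)$. So they agree
on $Y$, and the exchange is idle.

Suppose their layers differ. Removing $\{p\} \cup \pi$ from all layers makes
$p$ and $\pi$ empty, turns the other three layers of $\rho$ into
$$ \{G_\rho^{1-i}\}, \quad \{H_\rho^{1-j}\} \quad {\rm and} \quad
\{G_\rho^{1-i},H_\rho^{1-j}\}, $$
and changes nothing else. So the two layers are $p$ and $\pi$. The row in
layer $\pi$ contains no twin of $c$. Hence the row in layer $p$ does not
contain $(c,1-a)$, and thus contains $(c,a)$. The exchange is therefore of the
form (\ref{eqlink}), and both results are in $r$ by the definition of $r_\pi$.

Now take the gate of $\rho$. Two different rows of $r$ that agree on its
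left-hand side have the same content, and both their layers belong to $\rho$.
The exchange is idle unless these layers are $\rho^{01}$ and $\rho^{10}$, or
$\rho^{00}$ and $\rho^{11}$. It turns either pair into the other, so the
results are in $r$ by (\ref{eqgate}). This proves Theorem~\ref{theorgen}. \qed

\section{From many rows to three} \label{secthree}

\begin{theor} \label{theorthree}
The generation problem reduces in polynomial time to the implication problem
for the triangle, with a full instantiation and with MVDs as premises.
\end{theor}

The plan is to build a chain that passes through the codes of all initial
rows. Its control part is the chain of Section~\ref{secchains}.

\subsection{The construction}

Let an instance of the generation problem be given, with attributes $V$, MVDs
$\Sigma$, initial rows $t_0,\ldots,t_m$ and target $t$. Put $T := 4m+1$. The
control attributes are the set $K$ of Section~\ref{secchains} for this $T$.
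The data attributes are $D := V \times \{0,1\}$, and $U := K \cup D$. Viewing
rows over $V$ as mappings to $\{0,1\}$, define
$$ \begin{array}{lll}
D_{4i} := \widehat{t_i} & D_{4i+1} := D - \widehat{t_i} & (0 \leq i \leq m),
\\[1ex]
D_{4i+2} := \widehat{t_i} \cap \widehat{t_{i+1}} \qquad &
D_{4i+3} := D - \widehat{t_{i+1}} \qquad & (0 \leq i < m).
\end{array} $$
Consecutive sets $D_k$ are disjoint. So the rows
$$ L_k := \row{\lambda_k}{D_k} \qquad (0 \leq k \leq T) $$
form a chain over $U$. The row $M_k$ of this chain has layer $\mu_k$, and
$M_{T-1}$ has empty content. We call the $\lambda_{4i}$ the {\em working
layers}. Note that $\lambda_{T-1}$ is one of them.

The set $\Sigma'$ consists of the following MVDs over $U$.
\begin{enumerate}
\item
The dependencies $\delta_1,\ldots,\delta_{T-1}$ of the chain $L_0,\ldots,L_T$.
\item
The {\em transfer\/} $K_0 \mvd (K - K_0) \mid D$.
\item
For each $X \mvd Y \mid Z$ in $\Sigma$, its {\em copy\/}
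$$ K \cup (X \times \{0,1\}) \mvd Y \times \{0,1\} \mid Z \times \{0,1\}. $$
\item
The {\em exit\/}
$$ \lambda_T \cup (D - \widehat t\,) \mvd \lambda_{T-1} \cup \widehat t \mid
\mu_{T-1}. $$
\end{enumerate}
The conclusion is $\sigma := \jd{U - L_0,\ U - L_1,\ U - M_0}$. The rows
$L_0$, $L_1$ and $M_0$ are nonempty and partition $U$, so $\sigma$ comes from
a full instantiation of the triangle. Since $K$ has $O(T^2)$ elements, the
construction takes polynomial time.

\subsection{Correctness proof}

Let $C := \cl_\Sigma(\{t_0,\ldots,t_m\})$. By Lemma~\ref{lemmachase}, we must
show that $t \in C$ if and only if $\Sigma'$ generates $\emptyset$ from $L_0$,
$L_1$ and $M_0$. We use two properties of codes. First, two codes that agree
on one twin of an attribute agree on both. Second, the only code disjoint from
$D - \widehat u$ is $\widehat u$.

\paragraph{If $t \in C$.}
By Lemma~\ref{lemmasquare}, all $L_k$ and $M_k$ are generated. They include
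the rows $L_{4i} = \row{\lambda_{4i}}{\widehat{t_i}}$. These are all disjoint
from $K_0$, so the transfer applies to $L_{4i}$ and $L_{T-1}$, and gives
$\row{\lambda_{T-1}}{\widehat{t_i}}$. Within this layer, the copies imitate the
exchanges of $\Sigma$. Hence $\row{\lambda_{T-1}}{\widehat t\,}$ is generated.
This row and $M_{T-1} = \mu_{T-1}$ are the two right-hand parts of the exit.
Their exchange by the exit produces $\emptyset$.

\paragraph{If $t \notin C$.}
Let $r$ consist of all $L_k$, all $M_k$, and all rows
$\row{\lambda_{4i}}{\widehat u}$ with $0 \leq i \leq m$ and $u \in C$. Then $r$
contains $L_0$, $L_1$ and $M_0$. It does not contain $\emptyset$, since all
its layers are nonempty. It remains to show that $r$ is closed under
$\Sigma'$. Every working layer holds exactly the codes of the members of $C$,
and every other layer holds a single row. So two different rows of $r$ in the
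same layer have codes as contents.

We go through the four kinds of dependencies. In each case, let $v$ and $v'$
be different rows of $r$ that agree on the left-hand side.
\begin{enumerate}
\item
{\em The dependency $\delta_j$.} Its left-hand side is $\lambda_j \cup D_j$.

Suppose $v$ and $v'$ have the same layer. If $j$ is not of the form $4i+2$,
then $D_j$ contains a twin of every attribute of $V$. This forces $v=v'$,
which we have excluded. If $j = 4i+2$, then $D_j$ contains a twin of every
attribute outside $t_i \sd t_{i+1}$. So $v$ and $v'$ differ only inside
$$ (t_i \sd t_{i+1}) \times \{0,1\} = D_{j-1} \sd D_{j+1}. $$
This set is contained in the part $Z$ of $\delta_j$, so the exchange is idle.

Suppose the layers differ. By Theorem~\ref{theorsep}, both are among the
layers of the four rows $L_{j-1}$, $M_{j-1}$, $L_{j+1}$ and $M_j$. At most one
of these layers is a working layer. So one of our rows, say $v$, is among
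these four rows, and is disjoint from $L_j$. Then $v'$ is disjoint from $L_j$
as well. If $v'$ lies in a working layer $\lambda_{4i}$, then $j = 4i \pm 1$
and $D_j = D - \widehat{t_i}$, which forces $v' = L_{4i}$. In any case $v'$ is
also among the four rows. By Lemma~\ref{lemmasquare}, so are the results of
the exchange.
\item
{\em The transfer.} If $v$ and $v'$ have the same layer, the exchange is idle.
Otherwise both lie in working layers, by Theorem~\ref{theorsep}. The exchange
swaps their contents, and all working layers hold the same contents.
\item
{\em A copy.} The left-hand side contains $K$, so $v$ and $v'$ lie in the same
layer, which must be a working layer. The results are in $r$ because $C$ is
closed under $\Sigma$.
\item
{\em The exit.} Its left-hand side contains a twin of every attribute of $V$,
so $v$ and $v'$ cannot have the same layer. By Theorem~\ref{theorsep} with
$j=T$, one of them is $M_{T-1}$ and the other is some
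$\row{\lambda_{T-1}}{\widehat u}$ with $u \in C$. As $M_{T-1}$ has empty
content, $\widehat u$ is disjoint from $D - \widehat t$. Thus $t = u \in C$, a
contradiction. So this case does not occur.
\end{enumerate}
This proves Theorem~\ref{theorthree}. \qed

\subsection{Consequences for complexity}

\begin{corol} \label{cormain}
The following problems are EXPTIME-complete:
\begin{enumerate}
\item
whether a decomposition into three projections is lossless under a given set
of MVDs;
\item
whether a set of JDs implies a JD;
\item
whether two sets of JDs are equivalent.
\end{enumerate}
\end{corol}
{\bf Proof.} All three are in EXPTIME by Fact~\ref{factchase}. The first two
are hard by Theorems \ref{theorgen} and~\ref{theorthree}. For the third,
$\Sigma \models \sigma$ holds if and only if $\Sigma$ and $\Sigma \cup
\{\sigma\}$ are equivalent. \qed

\bigskip
By the time hierarchy theorem, none of these problems is in P\@. Moreover,
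unless ${\rm NP} = {\rm EXPTIME}$, no sound and complete proof system for JDs
has proofs of polynomial length that can be checked in polynomial time.

\section{Cyclic shapes} \label{seccyclic}

To finish the proof of Theorem~\ref{theormain}, we reduce the triangle to an
arbitrary cyclic shape. As in other dichotomies for acyclicity, such as that
of Atserias and Kolaitis for bag consistency \cite{ak}, it is enough to treat
two families. Over the type variables $a_1,\ldots,a_n$, the {\em simplex
shape\/} ($n \geq 3$) consists of all sets of $n-1$ variables. The {\em cycle
shape\/} ($n \geq 4$) consists of $a_1a_2,\ a_2a_3,\ \ldots,\ a_na_1$. In this
section, a shape is called {\em hard\/} if its implication problem is
EXPTIME-hard for full instantiations and MVDs as premises. We have shown that
the triangle is hard.

\begin{propo} \label{propofamilies}
Every simplex shape and every cycle shape is hard.
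\end{propo}
{\bf Proof.} Let $\Sigma$ be a set of MVDs over $U$, let $P_1,P_2,P_3$ be a
partition of $U$ into nonempty sets, and let $\sigma$ be the JD
$\jd{U-P_1,U-P_2,U-P_3}$.

For the simplex, take new attributes $E_4,\ldots,E_n$ and put $P_i := \{E_i\}$
for $i \geq 4$. Instantiate each $a_i$ by $P_i$. Obtain $\Sigma'$ by adding all
new attributes to every left-hand side in $\Sigma$. Then the set
$$ \cl_\Sigma(\{P_1,P_2,P_3\}) \cup \{P_4,\ldots,P_n\} $$
is closed under $\Sigma'$, since a row $P_i$ with $i \geq 4$ agrees with no
other row on a left-hand side. So this set equals
$\cl_{\Sigma'}(\{P_1,\ldots,P_n\})$. By Lemma~\ref{lemmachase}, $\Sigma'$
implies the new JD if and only if $\Sigma \models \sigma$.

For the cycle, replace $P_3$ by disjoint copies $Q_3,\ldots,Q_n$. Instantiate
$a_1$ by $P_1$, $a_2$ by $P_2$, and $a_k$ by $Q_k$ for $k \geq 3$. Call the
resulting JD $\sigma'$. Obtain $\Sigma'$ from $\Sigma$ by replacing each
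attribute of $P_3$ by all its copies, and adding
$$ Q_k \mvd Q_{k+1} \qquad {\rm and} \qquad Q_{k+1} \mvd Q_k \qquad
(3 \leq k < n). $$

Suppose $r$ satisfies $\Sigma$ and violates $\sigma$, as witnessed by a tuple
$t \notin r$. Repeat the values of $P_3$ in every $Q_k$. The resulting
relation satisfies $\Sigma'$; the added MVDs hold because each $Q_k$
determines all the others. The tuple $t$, extended in the same way, shows that
this relation violates $\sigma'$.

Conversely, suppose $\Sigma \models \sigma$. Let $r'$ satisfy $\Sigma'$, and
let $t$ agree with some tuple of $r'$ on each component of $\sigma'$. Start
from a tuple of $r'$ that agrees with $t$ on $P_2 \cup Q_3$. For $k =
3,\ldots,n-1$ in turn, use $Q_k \mvd Q_{k+1}$ to give it the $Q_{k+1}$-part of
a tuple that agrees with $t$ on $Q_k \cup Q_{k+1}$. We obtain a tuple of $r'$
that agrees with $t$ outside $P_1$. Symmetrically, starting from $Q_n \cup
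P_1$, we obtain one that agrees with $t$ outside $P_2$. A third tuple agrees
with $t$ on $P_1 \cup P_2$. Now regard the copies of each attribute of $P_3$
as one attribute, whose values are lists. Then $r'$ becomes a relation over
$U$ that satisfies $\Sigma$, and hence $\sigma$. The three tuples show that $t
\in r'$. So $\Sigma' \models \sigma'$. \qed

\begin{propo}
Every cyclic shape is hard.
\end{propo}
{\bf Proof.} Let $\Gamma = e_1,\ldots,e_p$ be cyclic. By
Fact~\ref{factacyclic}, its graph has a clique contained in no $e_i$, or a
chordless cycle of length at least four. In the first case let $N$ be a
minimal such clique. It has at least three elements, and the maximal sets
among the $e_i \cap N$ form the simplex shape on $N$. In the second case let
$N$ be the vertex set of the cycle. Then the maximal sets among the $e_i \cap
N$ form the cycle shape on $N$. Either way they form a shape $\Gamma_0$ that
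is hard by Proposition~\ref{propofamilies}.

Let $\inst_0$ be a full instantiation of $\Gamma_0$, and let $\Sigma_0$ be a
set of MVDs over its set $U_0$ of attributes. Extend $\inst_0$ to a full
instantiation $\inst$ of $\Gamma$, using one new attribute for each type
variable outside $N$. Obtain $\Sigma$ by adding the new attributes to every
left-hand side in $\Sigma_0$, and adding the MVD $\emptyset \mvd \{A\}$ for
each new attribute $A$.

A nonempty relation satisfies the added MVDs if and only if it is the
cartesian product of a nonempty relation $r_0$ over $U_0$ with nonempty unary
relations, one for each new attribute. Such a product satisfies $\Sigma$ if
and only if $r_0$ satisfies $\Sigma_0$. It satisfies $\inst(\Gamma)$ if and
only if $r_0$ satisfies the JD with components $\inst(e_i) \cap U_0$, and this
JD is equivalent to $\inst_0(\Gamma_0)$. Empty relations satisfy all JDs.
Hence $\Sigma \models \inst(\Gamma)$ if and only if $\Sigma_0 \models
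\inst_0(\Gamma_0)$. \qed

\bigskip
This completes the proof of Theorem~\ref{theormain}.

\section{Concluding remarks}

Acyclicity is known to characterize many desirable properties of database
schemas \cite{bfmy}. Theorem~\ref{theormain} adds one more: the acyclic shapes
are exactly those for which losslessness can be tested in polynomial time. This
characterization needs no complexity assumption. It remains true if functional
dependencies are allowed among the premises, since Facts \ref{factchase}
and~\ref{factmvd} were proved in that generality.

We have classified the conclusions, but we have placed no restriction on the
premises beyond being multivalued. Our reduction uses large left-hand sides,
whereas dependencies met in practice tend to have small ones. We do not know
the complexity when their size is bounded by a constant. We have also made no
attempt to optimize the polynomial blow-up of the reduction, so the precise
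exponent in the running time of an optimal algorithm remains to be determined.

\end{document}
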